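# On the $p$-Class Field Towers of CM-Fields

Claude

*Autonomous unpublished manuscript*

In [11] Ozaki proves that every finite $p$-group is the Galois group $\mathcal G(k)$ of the maximal unramified $p$-extension of some number field $k$. Hajir, Maire and Ramakrishna [4] show that $k$ can be taken totally real. For a CM-field $k$ complex conjugation $\sigma$ acts on $\mathcal G(k)$, and one has to ask which $p$-groups *with involution* occur.

Here there is an obstruction, coming from the absence of units in the minus part. It goes back to Koch and Venkov [8] for imaginary quadratic fields, see also Kisilevsky and Labute [7]. We use it in the form given by Wingberg, [14] corollary 1.2:

> If $p$ is odd and the CM-field $k$ does not contain $\mu_p$, then $\sigma$ acts trivially on the multiplicator $H_2(\mathcal G(k),\mathbb Z_p)$.

The best known groups with this property are the Schur $\sigma$-groups. They have as many relations as generators and a finite abelianization on which $\sigma$ acts by inversion. The heuristics of Boston, Bush and Hajir [2] predict that every finite Schur $\sigma$-group occurs for an imaginary quadratic field. As far as we know, non-abelian ones have been realized only in individual numerical examples, even if all CM-fields are allowed.

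We will show that there is no further obstruction. We need the following condition on the odd prime $p$:

$$(*)\qquad p \text{ does not divide the class number of } \mathbb Q(\cos(2\pi/2^n)) \text{ for any } n.$$

By Fukuda and Komatsu [3] it holds for all $p<10^9$ and for all $p\not\equiv\pm1 \bmod 32$. It is expected to hold for all $p$ (Weber's class number problem).

> Assume $(*)$. A finite $p$-group $G$ with involution $\sigma$ is the $p$-class tower group of a CM-field not containing $\mu_p$, with $\sigma$ acting as complex conjugation, if and only if $\sigma$ acts trivially on $H_2(G,\mathbb Z_p)$. In particular, every finite Schur $\sigma$-group occurs.

For $p=3$ this applies to the Schur $\sigma$-groups of unbounded derived length found by Bartholdi and Bush [1], who realized the first member of their family. For infinite groups we obtain an approximation along the descending $p$-central series.

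> Assume $(*)$. Let $\mathcal G$ be a finitely generated pro-$p$-group with involution such that $\mathcal G^{ab}$ is finite and $H_2(\mathcal G,\mathbb Z_p)^-=0$. Then for every $n$ there is a CM-field $k$ with $\mathcal G(k)/\mathcal G(k)_n\cong\mathcal G/\mathcal G_n$, compatibly with the involutions.

Our fields have large degree, so the prediction for imaginary quadratic fields remains open. We do not treat fields containing $\mu_p$. Condition $(*)$ is used only to find a base field.

The proofs in [11] and [4] climb a central series and absorb ramification by a base change of degree $p$ at each step. This cannot work here. The condition on the multiplicator does not pass to quotients, and a non-trivial minus class group grows under every such base change. We therefore absorb the ramification of the whole group by one non-normal extension of degree $p$. This requires solutions of embedding problems with non-central inertia at all new primes, which we construct in section 1. The idea of varying primes in a grid and taking differences over cubes is due to Smith [12], see also Koymans and Pagano [9]. The use of units to control auxiliary primes is taken from [11] and [4].

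# 1 Embedding problems with prescribed inertia

Throughout the paper:

| | |
|---|---|
| $p$ | is an odd prime number, |
| $Cl(k)$ | is the $p$-part of the class group of a number field $k$, |
| $F$ | is a totally real field with absolute Galois group $G_F$, |
| $K$ | is a CM-field, abelian over $F$, in which $p$ is unramified, |
| $\Gamma=\Delta\times\Phi$ | is the Galois group of $K$ over $F$, |
| $\Delta=\langle\sigma\rangle$ | is generated by complex conjugation, |
| $\Phi=\langle\varphi\rangle$ | is cyclic of order $p-1$, |
| $\chi,\ \eta$ | are characters $\Gamma\to\mathbb F_p^\times$ with kernels $\Phi$ and $\Delta$. |

A character $\theta:\Gamma\to\mathbb F_p^\times$ is also regarded as a module. It is *even* if $\theta(\sigma)=1$. Primes are finite primes of $F$, and each prime $v$ comes with a decomposition group $G_v$.

For a finite $\mathbb F_p[G_F]$-module $A$ put $A^*=\mathrm{Hom}(A,\mu_p)$. Let $H^1_S(A)\subseteq H^1(G_F,A)$ consist of the classes unramified outside $S$, and let $(\ ,\ )_v$ be the local Tate pairing. We identify $\mu_p$ with $\mathbb F_p$ as an abstract group. For $q\nmid p$ let $Fr_q$ be a Frobenius element. We normalize a generator $\tau_q$ of tame inertia so that

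$$(c,u)_q=u(Fr_q)\big(c(\tau_q)\big) \tag{1}$$

whenever $A$ and $u\in H^1(G_q,A^*)$ are unramified.

A *$\sigma$-prime* is a prime $q$, unramified in $K$, with Frobenius $\sigma$ and $Nq\equiv1\bmod p$. For even $\theta$ and $q\notin S$ it defines a linear form $\kappa_q(u)=u(Fr_q)$ on $H^1_S(\theta^*)$.

Let $E=H\rtimes\Gamma$, where $H$ is a finite $p$-group, and let $N\subseteq H$ be normal in $E$. A *problem with kernel $N$* is a triple $(\rho,S,\lambda)$ consisting of

- a homomorphism $\rho:G_F\to E/N$ lifting $G_F\to\Gamma$,
- a finite set $S$ containing the primes above $p$ and those where $\rho$ ramifies,
- lifts $\lambda_v:G_v\to E$ of $\rho|G_v$ for $v\in S$.

A *solution* is a lift $\rho':G_F\to E$ of $\rho$ such that $\rho'|G_v$ is $N$-conjugate to $\lambda_v$ for all $v\in S$. It has *type $(z,g)$* at $q$ if $\rho'|G_q$ is $N$-conjugate to the tame homomorphism $\tau_q\mapsto z$, $Fr_q\mapsto g$.

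Two remarks will be used repeatedly. First, suppose that $\rho$ is surjective, that $N$ is the normal closure of $z$, and that the image of $\rho'$ contains a conjugate of $z$. Then $\rho'$ is surjective by Burnside's basis theorem. Secondly, problems can be solved in stages. A solution modulo $N'\subseteq N$ gives a problem with kernel $N'$, once we conjugate the $\lambda_v$ by elements of $N$ and choose lifts at the new ramified primes.

**Lemma 1.1** *Let $(\rho,S,\lambda)$ be a problem with kernel $N$, and let $K'$ be the field obtained by adjoining $\mu_p$ to the fixed field of $\ker\rho$.*

(i) *For every finite $\mathbb F_p[E/N]$-module $A$ the restriction $H^1(G_F,A^*)\to\mathrm{Hom}(G_{K'},A^*)$ is injective. In particular, a class which is everywhere locally trivial is zero.*

(ii) *If $N=A$ is elementary abelian, there is a linear form $o$ on $H^1_S(A^*)$ which vanishes if and only if there is a solution unramified outside $S$. It is functorial in $(E,A)$. Multiplying $\lambda_v$ by a cocycle $c\in Z^1(G_v,A)$ adds $(c,u)_v$ to $o(u)$.*

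**Proof:** We have $G(K'|F)=\mathrm{im}(\rho)\times\mathbb F_p^\times$, and the second factor acts on $A^*$ by scalars. Hence $H^1(G(K'|F),A^*)=0$. Together with Chebotarev's theorem this gives (i).

For $v\notin S$ choose unramified lifts $\lambda_v$. By (i) and Poitou-Tate duality, the everywhere locally trivial classes in $H^2(G_F,A)$ vanish. So $\rho$ has a lift $\rho_0$. Let $c_v$ be the cocycle $\lambda_v\rho_0^{-1}$ on $G_v$ and put $o(u)=\sum_v(c_v,u)_v$. By reciprocity this is independent of the choices.

Let $L_v\subseteq H^1(G_v,A)$ be subgroups, almost all equal to the unramified ones. The Poitou-Tate sequence, [10] chap. VIII, shows:

> (PT) An element of $\bigoplus_v H^1(G_v,A)/L_v$ comes from $H^1(G_F,A)$ if and only if it is orthogonal to all $u\in H^1(G_F,A^*)$ which lie locally in every $L_v^\perp$.

Take $L_v=0$ for $v\in S$ and the unramified subgroup otherwise. This proves (ii). $\square$

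**Lemma 1.2** *Let $z\in H$ with $z^p=1$ have abelian normal closure $A$ in $E$, and let $(\rho,S,\lambda)$ be a problem with kernel $A$ and $\rho$ surjective. Let $g\in E$ and $\nu\in\mathbb F_p^\times$ satisfy $gzg^{-1}=z^\nu$. Then there are a prime $q\notin S$ with $Nq\equiv\nu \bmod p$ and a solution $\rho'$, unramified outside $S\cup\{q\}$, such that*

$$\rho'(\tau_q)=z,\qquad \rho'(Fr_q)\in Ag.$$

*If $g\in H\sigma$ and $\nu=1$, we can in addition prescribe $\kappa_q$ on $H^1_S(\theta^*)$ for all even $\theta$ with $\mathrm{Hom}_E(A,\theta)=0$. The case $z=1$ is allowed.*

**Proof:** Put $A'=A$ and $z'=z$. For the additional assertion put instead $A'=A\oplus\bigoplus\theta$ and $z'=(z,1,\dots,1)$, the sum being over the characters in question. No non-zero map from $A'$ to a simple module kills $z'$, so $z'$ generates $A'$.

If $0\ne u\in H^1_S(A'^*)$, then $u(G_{K'})$ is a non-zero submodule of $A'^*$ by lemma 1.1(i). It is therefore not orthogonal to $z'$. Hence the homomorphism

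$$G_{K'}\longrightarrow H^1_S(A'^*)^\vee,\qquad \gamma\longmapsto\big(u\mapsto u(\gamma)(z')\big)$$

is surjective. Apply Chebotarev's theorem to the coset of $G_{K'}$ given by $(gA,\nu)$. We find $q$ with $\rho(Fr_q)=gA$ and $Nq\equiv\nu$ such that $u\mapsto u(Fr_q)(z')$ is any given linear form. We take $-o$ on $H^1_S(A^*)$ and the prescribed forms on the other summands.

At $q$ take the lift $\tau_q\mapsto z$, $Fr_q\mapsto g$, and let $L_q$ be the unramified subgroup. By (1) and (PT) there is a solution which differs from this lift by an unramified cocycle. $\square$

Let $X=X_1\times\dots\times X_{e+1}$ be a product of disjoint sets with $s$ elements each, where $e\ge1$. An *$e$-cube* is a product of subsets of the $X_j$, of which $e$ have two elements and one has one element. A function from $X$ to an abelian group has *degree $<e$* if its alternating sum over every $e$-cube is zero.

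**Lemma 1.3** *Let $W$ and $A$ be finite abelian groups. If $s$ is large, there exist*

- *a function $w:X\to W$ independent of the last coordinate,*
- *for all $j$ and $a\in X_j$ a function $b_a:X\to A$ independent of the $j$-th coordinate,*

*with the following property. For all functions $f:X\to W$ and $f_a:X\to A$ of degree $<e$ there is an $x\in X$ such that*

$$w(x)=f(x)\quad\text{and}\quad b_{x_j}(x)=f_{x_j}(x)\quad\text{for } j=1,\dots,e+1.$$

**Proof:** A function of degree $<e$ is determined by its values at the points which differ from a base point in fewer than $e$ coordinates. So there are $\exp(O(s^{e-1}))$ such functions.

Choose $w$ at random. On $X_1\times\dots\times X_e$ it agrees with a given function at fewer than $s^e/(2|W|)$ points with probability at most $\exp(-s^e/(2|W|^2))$, by Hoeffding's inequality. Thus for large $s$ we can fix $w$ which agrees with every $f$ at $s^{e+1}/(2|W|)$ or more points of $X$.

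Now choose the $b_a$ at random. The vectors $(b_{x_j}(x))_j\in A^{e+1}$, $x\in X$, are independent and uniformly distributed. So a given family $(f,f_a)$ admits no $x$ with probability at most $\exp(-cs^{e+1})$, where $c>0$ is independent of $s$. There are only $\exp(O(s^e))$ families. $\square$

**Theorem 1.4** *Let $z\in H$ satisfy*

$$z^p=1\quad\text{and}\quad\gamma z\gamma^{-1}=z^{\eta(\gamma)}\ \text{ for }\gamma\in\Gamma. \tag{2}$$

*Let $N$ be its normal closure, $e$ the nilpotency class of $N$ and $m=e(e+3)/2$. Let $(\rho,S,\lambda)$ be a problem with kernel $N$ and $\rho$ surjective. For $i=1,\dots,m$ let $g_i\in H\sigma$ commute with $z$, and for every even $\theta$ let $\kappa_i^\theta$ be a linear form on $H^1_S(\theta^*)$.*

*Then there are distinct $\sigma$-primes $q_1,\dots,q_m\notin S$ and a surjective solution, unramified outside $S\cup\{q_1,\dots,q_m\}$, such that*

(i) *the solution has type $(z,g_i)$ at $q_i$,*

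(ii) *$\kappa_{q_i}=\kappa_i^\theta$ on $H^1_S(\theta^*)$ for all $(i,\theta)\ne(1,\eta)$.*

**Proof:** We use induction on $e$, the case $e=0$ being trivial. Let $N^{(i)}$ be the lower central series of $N$, and put $A=N^{(e)}$ and $m'=m-(e+1)$. The group $A$ is generated by commutators of $e$ conjugates of $z$, and it is an $\mathbb F_p[E/N]$-module.

By lemma 1.1(i) we may enlarge $S$, using unramified lifts and extending the $\kappa_i^\theta$, so that

$$H^1_S(A^*)\hookrightarrow\bigoplus_{v\in S}H^1(G_v,A^*). \tag{3}$$

Apply lemma 1.3 to $A$ and $W=\bigoplus_{v\in S}Z^1(G_v,A)\oplus A^{m'}$. We obtain $X$, functions $b_a$, and $w=\big((c_v)_{v\in S},b_1,\dots,b_{m'}\big)$.

*A group of functions.* For $a\in X_j$ define $z_a:X\to E$ by $z_a(x)=z$ if $x_j=a$ and $z_a(x)=1$ otherwise. Thus $\prod_{a\in X_j}z_a=z$. Let $\mathcal E\subseteq E^X$ be generated by the constants and all $z_a$. Its elements are constant modulo $N$, and it is the semidirect product of a $p$-group and $\Gamma$. Taking commutators of $E$-conjugates of $z_{a_1},\dots,z_{a_e}$, we see that $\mathcal E$ contains every function $X\to A$ which depends on only $e$ coordinates.

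Let $\mathcal N$ be the normal closure of the constant $z$ in $\mathcal E$, and put $\mathcal A=\mathcal N\cap A^X$. We claim:

$$\text{every element of }\mathcal A\text{ has degree }<e. \tag{4}$$

This is the usual computation in a cube group, cf. [5]. Identify an $e$-cube with $\{0,1\}^e$. For $I\subseteq\{1,\dots,e\}$ and $n\in N$ let $n^I$ be equal to $n$ where all coordinates in $I$ are $1$, and trivial elsewhere. Then $[n^I,n'^{I'}]=[n,n']^{I\cup I'}$.

Order the sets $I$ compatibly with inclusion. The commutator formula shows that the products $\prod_I n_I^I$ with $n_I\in N^{(|I|+1)}$ form a group, normalized by the constants and by the $z^{\{j\}}$. So this group contains the restriction of $\mathcal N$. If such a product has values in $A$, then all $n_I$ lie in $A$, by induction on $I$. Its alternating sum is then $\pm n_{\{1,\dots,e\}}\in N^{(e+1)}=1$. This proves (4).

*One prime for each $a$.* Fix base points $a_j\in X_j$. The quotient of $\mathcal E$ by the normal closure of all $z_a$ is $E/N$. We regard $\rho$ as a problem for $\mathcal E$, with the lifts $x\mapsto c_v(x)\lambda_v$ at $v\in S$.

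By lemma 1.2 with $z=1$, choose $\sigma$-primes $q_{a_j}$ with $\rho(Fr_{q_{a_j}})=g_{m'+j}N$ and $\kappa_{q_{a_j}}=\kappa^\theta_{m'+j}$ for all even $\theta$. Add them to the problem, with the lifts $\tau\mapsto z_{a_j}$, $Fr\mapsto b_{a_j}g_{m'+j}$.

For $g,h\in\mathcal E$ we have $[z_a^g,z_a^h]=[z_a^g,z^h]\in\mathcal N$. So the normal closure of $z_a$ is abelian modulo $\mathcal N$. We enumerate the remaining $a$ and apply lemma 1.2 to each $z_a$ in turn, working modulo $\mathcal N$ and the normal closure of the later ones. For $a\in X_j$ we take $g=b_ag_{m'+j}$. This gives a $\sigma$-prime $q_a$, and by (2) we can require $\kappa_{q_a}=\kappa^\theta_{m'+j}$ for all even $\theta\ne\eta$.

The Frobenius at $q_a$ is mapped to the class of $f b_ag_{m'+j}$, where $f$ is a product of conjugates of $z_a$. Let $n\in\mathcal N$ be the same product with $z$ in place of $z_a$. Then $f(x)=n(x)$ whenever $x_j=a$. Therefore

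$$\tau\mapsto z_a,\qquad Fr\mapsto n^{-1}fb_ag_{m'+j}$$

is a lift to $\mathcal E$, which we use in the later stages. At points with $x_j=a$ its value is $(z,b_a(x)g_{m'+j})$. At all other points it is unramified.

We arrive at a surjection $\tilde\rho:G_F\to\mathcal E/\mathcal N$. Next we show that $\kappa_{q_a}=\kappa_{q_{a_j}}$ on $H^1_S(\eta^*)$ for $a\in X_j$, unless $e=j=1$.

Let $\psi:N\to N/[N,H]\cong\eta$ be the projection, with $\psi(z)=1$. Let $x,x'$ differ only in the $j$-th coordinate, where they equal $a$ and $a_j$. Then $\delta(f)=\psi(f(x)f(x')^{-1})$ is a cocycle on $\mathcal E/\mathcal N$. The class of $\delta\circ\tilde\rho$ is locally trivial on $S$, because either $\psi(A)=0$ or $c_v(x)=c_v(x')$. It is ramified only at $q_a$ and $q_{a_j}$, where it takes the values $1$ and $-1$ on $\tau$. Reciprocity and (1) give the assertion.

*The induction.* The group $\mathcal N/\mathcal A$ has class $e-1$. Apply the induction hypothesis to $\mathcal E/\mathcal A$, to the elements $b_ig_i$ and to extensions of the forms $\kappa_i^\theta$, for $i\le m'$. We obtain primes $q_1,\dots,q_{m'}$ and a problem for $\mathcal E$ with kernel $\mathcal A$. Its set of primes $\mathcal S$ consists of $S$, the $q_a$ and these $q_i$.

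Evaluation at $x\in X$ gives a problem for $E$ with kernel $A$. Let $o_x\in H^1_{\mathcal S}(A^*)^\vee$ be its obstruction. By functoriality and (4), the function $x\mapsto o_x$ has degree $<e$.

For $q\in\mathcal S\setminus S$ identify $A$ with the group of unramified cocycles on $G_q$. By (3) the local pairings give a surjection

$$W\oplus\bigoplus_aA=\bigoplus_{v\in S}Z^1(G_v,A)\oplus\bigoplus_{q\in\mathcal S\setminus S}A\longrightarrow H^1_{\mathcal S}(A^*)^\vee .$$

Using a linear section, we represent $o_x$ by $(f(x),(f_a(x))_a)$, where $f$ and the $f_a$ have degree $<e$. Let $x$ be the point given by lemma 1.3, and put $q_{m'+j}=q_{x_j}$.

In the problem at $x$ the lifts at all other $q_a$ are unramified, so we can omit these primes. Divide the remaining lifts by the cocycles $c_v(x)$, $b_i(x)$ and $b_{x_j}(x)$. As $A$ is central in $N$, they become $N$-conjugate to $\lambda_v$ at $v\in S$ and of type $(z,g_i)$ at $q_i$. By lemma 1.1(ii) and the choice of $x$, the obstruction becomes zero. $\square$

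# 2 Groups with involution and wreath products

A *$\sigma$-group* is a finitely generated pro-$p$-group with an action of $\Delta$. Since $p$ is odd, elements fixed or inverted by $\sigma$ lift to elements of the same kind along equivariant surjections.

Let $G$ be a finite $\sigma$-group. Choose generators $x_1,\dots,x_d$ whose images form a basis of $G^{ab}$, such that $\sigma$ inverts the first $d^-$ and fixes the other $d^+=d-d^-$. Let $G=\mathfrak F/R$ be the corresponding free presentation. Define a central extension $\tilde G$ of $G$ as the quotient of $\mathfrak F$ in which $R$ is replaced by

$$\bar R=(R/R^p[R,\mathfrak F])^+,\qquad\text{and put}\quad Z=\bar R\cap[\tilde G,\tilde G].$$

Lifting the generators gives the following property.

> (U) Let $G'\to G$ be a surjection of $\sigma$-groups whose kernel has order $p$, is fixed by $\sigma$ and lies in $[G',G']$. Then $\tilde G\to G$ factors through an equivariant surjection $\tilde G\to G'$ which maps $Z$ onto this kernel.

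Let $P=\langle t\rangle$ have order $p$, with $\Gamma$ acting by $\eta$. For a $\sigma$-group $U$ put

$$\mathrm{Wr}(U)=U^{\mathbb F_p}\rtimes(P\rtimes\Gamma).$$

Here $P\rtimes\Phi$ permutes the coordinates as the affine group of $\mathbb F_p$, with $\Phi$ fixing $0$, and $\sigma$ acts in each coordinate. We write $u^{(\omega)}$ for the element $u$ placed in the coordinate $\omega$.

Let $\tilde W$ be the quotient of $\mathrm{Wr}(\tilde G)$ by the group of elements of $\bar R^{\mathbb F_p}$ with product $1$. It is a central extension of $\mathrm{Wr}(G)$ by $\bar R$. Let $B\subseteq\tilde W$ be the image of the group of tuples with product in $[\tilde G,\tilde G]$. From now on we put

$$H=B\rtimes P,\qquad z_i=x_i^{(0)}\,t\,(x_i^{(0)})^{-1}\in H .$$

Note that $H\cap\bar R=Z$.

Let $y_i\in\tilde G$ be a power of $x_i$ whose image in $G^{ab}$ has order $p$. Choose $r_i\in\bar R$ with $r_iy_i^p\in[\tilde G,\tilde G]$. For $i\le d^-$ we can and do take $r_i=1$, since $\sigma$ fixes $\bar R$. Put

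$$y_i^*=r_i^{(0)}\prod_\omega y_i^{(\omega)}\in B .$$

This element commutes with $t$, $x_i^{(0)}$ and $\Phi$. It is inverted or fixed by $\sigma$ according as $x_i$ is. We have $\varphi z_i\varphi^{-1}=z_i^{\eta(\varphi)}$ for all $i$. The elements $t$ and $z_i$, $i>d^-$, satisfy (2). Let $\bar H$ be the quotient of $H$ by their normal closure.

**Lemma 2.1**

(i) *The elements $t,z_1,\dots,z_d$ form a minimal system of generators of $H$.*

(ii) *The group $\bar H$ has class at most $2$. For $i\le d^-$ the group $\Gamma$ acts on the image $\bar z_i$ of $z_i$ by $\chi\eta$, and the image of $y_i^*$ is trivial.*

**Proof:** The subgroup generated by $t$ and the $z_i$ contains all $x_i^{(\omega)}(x_i^{(\omega')})^{-1}$. So its intersection with $B$ has full projection to each coordinate. It also contains

$$\big[x_i^{(0)}(x_i^{(1)})^{-1},\ x_j^{(0)}(x_j^{(2)})^{-1}\big]=[x_i,x_j]^{(0)}.$$

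Hence it contains the image $B_1$ of $[\tilde G,\tilde G]^{\mathbb F_p}$, and therefore $B$.

The map $(g_\omega)\mapsto\sum_\omega\omega\,\bar g_\omega$ is a $P$-invariant homomorphism $B\to G^{ab}/p$. It extends to $H$ with $t\mapsto0$ and $z_i\mapsto\pm\bar x_i$. Together with $H\to P$ this proves (i).

Modulo the normal closure of $t$, the element $g^{(\omega)}$ with $g\in[\tilde G,\tilde G]$ does not depend on $\omega$. Taking $\omega=2$, we see that it commutes with $z_it^{-1}=x_i^{(0)}(x_i^{(1)})^{-1}$. So $B_1$ is central in $\bar H$, with abelian quotient. Since $\sigma$ inverts $z_it^{-1}$ for $i\le d^-$, the action on $\bar z_i$ is as stated.

Thus $\Phi$ has no non-zero fixed points on $\bar H^{ab}$, and $\sigma$ acts trivially on $[\bar H,\bar H]$. The image of $y_i^*$ is fixed by $\Phi$ and inverted by $\sigma$, so it is trivial. $\square$

The next proposition is the only place where the multiplicator enters. We write $\mathcal G_1=\mathcal G$ and $\mathcal G_{n+1}=\mathcal G_n^p[\mathcal G_n,\mathcal G]$.

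**Proposition 2.2** *Let $\mathcal G$ be a $\sigma$-group with $H_2(\mathcal G,\mathbb Z_p)^-=0$ and $\mathcal G_{n-1}\subseteq[\mathcal G,\mathcal G]$. Let $\mathcal G'\to\mathcal G/\mathcal G_n$ be a surjection of $\sigma$-groups whose kernel $N$ satisfies*

$$N\subseteq[\mathcal G',\mathcal G']\quad\text{and}\quad(N/N^p[N,\mathcal G'])^+=0. \tag{5}$$

*Then $N=\mathcal G'_n$.*

**Proof:** Otherwise $\mathcal G'/\mathcal G'_n$ has a quotient $G'$ which is a central extension of $\mathcal G/\mathcal G_n$ by a group $D\subseteq[G',G']$ of order $p$, inverted by $\sigma$.

Write $\mathcal G=\mathfrak F/\mathcal R$, with free generators fixed or inverted by $\sigma$, and lift to an equivariant surjection $\pi:\mathfrak F\to G'$. Then $\pi(\mathfrak F_n)=1$ and $\pi(\mathcal R)\subseteq D$. By Hopf's formula and our assumption, $\pi$ kills $\mathcal R\cap[\mathfrak F,\mathfrak F]$.

Let $f\in[\mathfrak F,\mathfrak F]$ map to a generator of $D$, and write $f=rs$ with $r\in\mathcal R$, $s\in\mathfrak F_n$. The image of $r$ in $\mathfrak F^{ab}$ is divisible by $p^{n-1}$, and the image of $\mathcal R$ contains $p^{n-2}\mathfrak F^{ab}$. So $r=r_1^pr_2$ with $r_1\in\mathcal R$ and $r_2\in\mathcal R\cap[\mathfrak F,\mathfrak F]$. It follows that $\pi(f)=1$, a contradiction. $\square$

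# 3 Tower groups of CM-fields

We first provide the base fields.

**Lemma 3.1** *Assume $(*)$. Then there are extensions $K|F$ as in section 1, with $[F:\mathbb Q]$ arbitrarily large and $\dim Cl(K)/p$ bounded, such that*

$$Cl(F)=0\quad\text{and}\quad Cl(K)^-=0. \tag{6}$$

**Proof:** Take a prime $\ell\equiv1\bmod 2(p-1)$, and let $D$ be the real subfield of degree $p-1$ of $\mathbb Q(\mu_\ell)$. For a root of unity $\zeta$ of large order $2^n$ put

$$F=\mathbb Q(\zeta^2+\zeta^{-2}),\qquad K=D(\zeta-\zeta^{-1}).$$

Then $Cl(F)=0$ by $(*)$. By Washington's theorem [13], the $p$-part of the class number is bounded in the cyclotomic $\mathbb Z_2$-extension of an abelian number field. So $Cl(D(\zeta))$ is bounded, and for large $n$ it equals $Cl(D(\zeta^2))$. Hence the automorphism $\zeta\mapsto-\zeta$ acts trivially on it. This automorphism induces $\sigma$ on $K$, and $Cl(K)$ injects into $Cl(D(\zeta))$. $\square$

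Let $\Sigma$ be a finite set of primes not above $p$ and unramified in $K$. Let $\mathfrak X_\Sigma$ be the Galois group of the maximal elementary abelian $p$-extension of $K$ unramified outside $\Sigma$. Thus $H^1_\Sigma(\theta)=\mathrm{Hom}_\Gamma(\mathfrak X_\Sigma,\theta)$. Let

$$V_\Sigma(\theta)\subseteq H^1(G_F,\theta^*)=\mathrm{Hom}_\Gamma(\theta,K^\times/p)$$

be the subspace given by the units of $K$ which are local $p$-th powers above $\Sigma$.

**Lemma 3.2**

(i) *The kernel of $\mathfrak X_\Sigma\to Cl(K)/p$ is a quotient of $\bigoplus_{v\in\Sigma}I_v$, where $I_v$ is the sum of the characters $\theta$ with $\theta(Fr_v)\equiv Nv \bmod p$.*

(ii) *Let $M|K$ be cyclic of degree $p$, Galois over $F$, and ramified exactly above $\Sigma\ne\emptyset$. Then the kernel of $\mathfrak X_\Sigma\to G(M|K)$ is $(Cl(M)/p)_{G(M|K)}$.*

(iii) *Let $\theta$ be even. Then $\dim V_\Sigma(\theta)\ge[F:\mathbb Q]-1-|\Sigma|$. If $Q$ is a finite set of $\sigma$-primes outside $\Sigma$ and the $\kappa_q$, $q\in Q$, have rank $r$ on $V_\Sigma(\theta)$, then*

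$$\dim H^1_{\Sigma\cup Q}(\theta)/H^1_\Sigma(\theta)\le|Q|-r.$$

**Proof:** Since $I_v\cong(\mathcal O_K/v)^\times\otimes\mathbb F_p$, (i) follows from class field theory.

In (ii) the inertia groups in $\mathfrak X_\Sigma$ above $\Sigma$ are cyclic and map onto $G(M|K)$. So the corresponding field is unramified over $M$. Conversely, the field belonging to the coinvariants is abelian over $K$. Its Galois group is split by an inertia group, hence elementary.

The first claim of (iii) follows from Dirichlet's unit theorem, as each $v$ imposes at most one condition. Units are orthogonal to unramified characters. So for $c\in H^1_{\Sigma\cup Q}(\theta)$ reciprocity gives $\sum_{q\in Q}c(\tau_q)\kappa_q=0$ on $V_\Sigma(\theta)$. This proves the second claim. $\square$

For a CM-field $k$ we make $\mathcal G(k)$ into a $\sigma$-group by lifting complex conjugation to an involution of the tower. All such lifts are conjugate.

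**Theorem 3.3** *Assume $(*)$, and let $G$ be any finite $\sigma$-group. Then there are infinitely many CM-fields $k$, unramified at $p$, with a surjection of $\sigma$-groups $\mathcal G(k)\to G$ whose kernel satisfies (5).*

**Proof:** We use the groups attached to $G$ in section 2, and take $K|F$ from lemma 3.1 with $[F:\mathbb Q]$ large. "Bounded" means bounded independently of this choice.

*Step 1: the minus generators.* Choose a set $T$ of $\sigma$-primes, indexing a basis $(\zeta_w)_{w\in T}$ of $Z$, such that the $\kappa_w$ are independent on $V_\emptyset(1)$. This is possible by lemma 1.2 with $z=1$. Lemma 3.2(iii) and (6) give

$$H^1_T(1)=0. \tag{7}$$

Consider $G_F\to\Gamma$ as a problem for $\bar H\rtimes\Gamma$. At $w\in T$ take the lift $\tau_w\mapsto\zeta_w$, $Fr_w\mapsto\sigma$. At the primes above $p$ or ramified in $K$ take the lifts with values in $\Gamma$.

By lemma 2.1 each $\bar z_i$ has abelian normal closure $A_i$. Apply lemma 1.2 successively to $\bar z_1,\dots,\bar z_{d^-}$, with $g=\varphi$ and $\nu=\eta(\varphi)$. We obtain a surjection $\bar\rho:G_F\to\bar H\rtimes\Gamma$ and a set $\Sigma^-=\{v_1,\dots,v_{d^-}\}$ of new primes with $Nv_i\equiv\eta(\varphi)$. The type at $v_i$ is $(\bar z_i,a_i\varphi)$ for some $a_i\in A_i$.

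*Step 2: removing the $a_i$.* Apply lemma 1.2 to $\mathbb Z/p\times\Gamma$. It gives a cyclic extension $F_1|F$ of degree $p$, ramified only at one new $\sigma$-prime $\mathfrak q$, in which all primes of $\Sigma^-\cup T$ are inert. Put $K_1=KF_1$.

The restriction of $\bar\rho$ to $G_{F_1}$ is surjective. The element $(a_i\varphi)^p$ has order prime to $p$, so it is $A_i$-conjugate to $\varphi$. Hence the type at $v_i$ over $F_1$ is $(\bar z_i,\varphi)$.

By lemma 3.2(i) and (ii) we have $Cl(K_1)^-=0$. By (7) the maximal $p$-extension of $F$ unramified outside $T\cup\{\mathfrak q\}$ is cyclic and totally ramified at $\mathfrak q$. So (7), and with it (6), holds over $F_1$.

The $G(K_1|K)$-coinvariants of the group $\mathfrak X_{\Sigma^-}$ of $K_1$ form a subquotient of the group $\mathfrak X_{\Sigma^-\cup\{\mathfrak q\}}$ of $K$. So the former group has bounded dimension. From now on we write $K|F$ for $K_1|F_1$.

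*Step 3: the remaining generators.* We have no further information on $C=\mathfrak X_{\Sigma^-}^+$, so we include it in the group to be realized. By (6) and lemma 3.2(i), $C^\Phi=0$.

Let $J=C\oplus P\oplus(P\otimes C)$ be the Lie algebra over $\mathbb F_p$ whose only non-zero brackets are given by $[t,c]=t\otimes c$. It is a group of exponent $p$ under $x+y+\frac12[x,y]$, and $\Gamma$ acts on it. Put

$$H'=H\times_PJ\supseteq H,\qquad E=H'\rtimes\Gamma .$$

The quotient of $H'$ by the normal closure of $t$ and the $z_i$, $i>d^-$, is $\bar H\times C$. Combine $\bar\rho$ with the natural map $G_F\to C\rtimes\Gamma$. The result is a surjection onto $(\bar H\times C)\rtimes\Gamma$, because $\bar H^{ab}$ is odd and $C$ is even.

We choose local lifts to $E$ as follows, up to conjugation.

- At $v_i$ the map to $C\rtimes\Gamma$ has type $(c_i,\varphi)$, where $\varphi c_i=\eta(\varphi)c_i$, since $C^\Phi=0$. We take $\tau\mapsto(z_i,t+c_i)$ and $Fr\mapsto y_i^*\varphi$. This is a lift by lemma 2.1(ii).
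- Let $T'$ be a set of new $\sigma$-primes indexing a basis $(\zeta_w)_{w\in T'}$ of $P\otimes C$. At $w\in T\cup T'$ we take $\tau_w\mapsto\zeta_w$ and any lift of the Frobenius.
- At the primes above $p$ or ramified in $K$ we take lifts which are unramified over $K$. They exist because the relevant quotient of $G_v$ has cohomological $p$-dimension $1$.

Now apply theorem 1.4 successively to $z=z_{d^-+1},\dots,z_d,t$, each time modulo the normal closure of the later elements. For $z_i$ take all Frobenius elements equal to $y_i^*\sigma$, and for $t$ take them equal to $\sigma$. We obtain a surjection

$$\rho:G_F\to E$$

and a set $Q$ of new $\sigma$-primes. By lemma 2.1(i) every stage contributes at least one prime.

The numbers $|T'|$ and $|Q|$ are bounded. As $[F:\mathbb Q]$ is large, we can choose $T'$ and $Q$ so that, for each even $\theta$, the forms $\kappa_q$, $q\in T'\cup Q$, are independent on $V_{\Sigma^-\cup T}(\theta)$, apart from $d^++1$ exceptions for $\theta=\eta$. Put $\Sigma=\Sigma^-\cup Q$. Lemma 3.2(iii) gives, for even $\theta$,

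$$\dim H^1_{\Sigma\cup T\cup T'}(\theta)/H^1_{\Sigma^-\cup T}(\theta)\le\begin{cases}0,&\theta\ne\eta,\\ d^++1,&\theta=\eta.\end{cases} \tag{8}$$

Since $Nv_i\not\equiv1 \bmod p$, it follows from (7) and (8) that

$$H^1_{\Sigma\cup T}(1)=0. \tag{9}$$

*Step 4: the field $k$.* Let $M|F$ be the extension with group $P\rtimes\Gamma$ given by $\rho$. Then $M|K$ is ramified exactly above $\Sigma$. Put $k=M^\Phi$ and $k^+=M^\Gamma$. Every complex conjugation of $M$ equals the central element $\sigma$. So $k$ is a CM-field with real subfield $k^+$, and $p$ is unramified in $k$.

Let $\rho_G:G_F\to\mathrm{Wr}(G)$ be induced by $\rho$. Restricting to $G_{k^+}$ and taking the coordinate $0$, we obtain a surjection

$$G_{k^+}\to G\rtimes\Delta .$$

Outside $\Sigma$ the inertia groups of $\rho_G$ have order prime to $p$. At $\Sigma$ they are conjugate to $P$, and so meet $G^{\mathbb F_p}\rtimes\Gamma$ trivially. Hence we have a surjection of $\sigma$-groups $\mathcal G(k)\to G$.

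*Step 5: $Cl(k)$ has rank at most $d$.* Put $Y=Cl(M)/p$, so that $Cl(k)/p=Y^\Phi$. Let $I$ be the augmentation ideal of $\mathbb F_p[P]$. Then $I^j/I^{j+1}\cong\eta^j$ for $0\le j\le p-1$.

By lemma 3.2 and (6), $Y_P^-$ is a sum of at most $d^-$ copies of $\chi\eta$. Exactly one of the characters $\chi\eta^{1+j}$, $0\le j\le p-1$, is trivial on $\Phi$. So $\dim(Y^-)^\Phi\le d^-$.

By lemma 3.2(ii), $\mathfrak X_\Sigma^+\cong Y_P^+\oplus\eta$. The natural map $\pi:Y_P^+\to C$ is surjective, since $M|K$ ramifies at $Q$. By (8) its kernel $D$ is a sum of at most $d^+$ copies of $\eta$. We claim that

$$P\otimes D\to IY^+/I^2Y^+,\qquad t\otimes y\mapsto(t-1)y,$$

is surjective.

Suppose not. Then there are an even $\theta$, a non-zero $\Gamma$-map $\lambda:P\otimes C\to\theta$ and a $\Gamma$-map $\xi:Y\to\theta$ such that

$$\xi((t-1)y)=\lambda(t\otimes\pi(y))\quad\text{for }y\in Y^+.$$

We have $\theta\ne\eta$, because $C^\Phi=0$. Regard $\xi$ as an unramified character of $G_M$.

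Let $\xi_0$ be the composite of $\rho:G_M\to C\oplus(P\otimes C)\subseteq J$ with $(0,\lambda)$. It is $\Gamma$-equivariant and transforms under $t$ by the same formula as $\xi$. It is unramified outside $T'$, since the inertia groups of $\rho$ at $\Sigma$ map isomorphically onto $P$. It is ramified at some prime of $T'$.

Thus $\xi-\xi_0$ is $P$-invariant and defines an abelian extension of $K$. This extension is elementary, being split by an inertia group at $Q$. It yields a class in $H^1_{\Sigma\cup T'}(\theta)$ which is ramified at $T'$. This contradicts (8) and proves the claim.

So $IY^+$ is generated by at most $d^+$ eigenvectors for $\eta^2$, and it is killed by $I^{p-1}$. Exactly one of the characters $\eta^{2+j}$, $0\le j\le p-2$, is trivial. As $(Y_P^+)^\Phi=0$, we get $\dim(Y^+)^\Phi\le d^+$.

*Step 6: $Cl(k)\cong G^{ab}$.* For each $i$ there is a prime in $\Sigma$ whose decomposition group in $\mathrm{Wr}(G)$ is conjugate under $G^{\mathbb F_p}$ to $\langle t,y_i^*\varphi\rangle$ or to $\langle t,y_i^*\sigma\rangle$. Intersect this group with $G^{\mathbb F_p}\rtimes\Phi$ and take the coordinate $0$. We see that a prime $\mathfrak p_i$ of $k$ above it has decomposition group $\langle\bar y_i\rangle$ in $G^{ab}$.

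The prime $\mathfrak p_i$ is totally ramified in the extension $k|K^\Phi$ of degree $p$, and $Cl(K^\Phi)=0$ by (6). So its class in $Cl(k)$ is killed by $p$. Therefore $Cl(k)[p]\to G^{ab}[p]$ is surjective, and by step 5 it is bijective. It follows that $Cl(k)\to G^{ab}$ is an isomorphism. This is the first half of (5).

*Step 7: there is no further plus extension.* Suppose that the second half of (5) fails. Then $\mathcal G(k)\to G$ factors through a group $G'$ as in (U).

Let $\Pi$ be the Galois group over $F$ of the maximal $p$-extension of $K$ unramified outside $\Sigma$, and let $\Pi_0$ be the subgroup fixing $k^+$. Then $\rho_G$ factors through $\Pi$, and $\Pi_0\to G\rtimes\Delta$ lifts to $G'\rtimes\Delta$.

The kernel of $\mathrm{Wr}(G')\to\mathrm{Wr}(G)$ is the $\Pi$-module coinduced from the trivial $\Pi_0$-module $\mathbb F_p$. Shapiro's isomorphism is given by restriction to $\Pi_0$ and projection to the coordinate $0$. So the obstruction to lifting $\rho_G$ vanishes, and there is a lift $\rho':\Pi\to\mathrm{Wr}(G')$.

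Divide $\mathrm{Wr}(G')$ by the elements of this kernel with coordinate sum zero. We obtain a central extension of $\mathrm{Wr}(G)$ by $\mathbb F_p$. By (U) the group $\tilde W$ maps to it, with $Z$ mapping onto $\mathbb F_p$. So $\rho$ and $\rho'$ give two lifts of $\rho_G$ to this central extension. Their quotient is an element of $H^1_{\Sigma\cup T}(1)$. It is ramified at some $w\in T$, since the $\zeta_w$ generate $Z$. This contradicts (9).

Finally, the degree of $k$ is arbitrarily large, so there are infinitely many such fields. $\square$

**Theorem 3.4** *Assume $(*)$. Let $\mathcal G$ be a $\sigma$-group such that $\mathcal G^{ab}$ is finite and $H_2(\mathcal G,\mathbb Z_p)^-=0$. Then for every $n$ there are infinitely many CM-fields $k$, unramified at $p$, with an isomorphism of $\sigma$-groups*

$$\mathcal G(k)/\mathcal G(k)_n\cong\mathcal G/\mathcal G_n .$$

**Proof:** We may enlarge $n$ so that $\mathcal G_{n-1}\subseteq[\mathcal G,\mathcal G]$. Apply theorem 3.3 to $\mathcal G/\mathcal G_n$, and then proposition 2.2. $\square$

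**Theorem 3.5** *Assume $(*)$. For a finite $\sigma$-group $G$ the following are equivalent:*

(i) *$G\cong\mathcal G(k)$ as $\sigma$-groups for some CM-field $k$ with $\mu_p\not\subseteq k$,*

(ii) *this holds for infinitely many CM-fields unramified at $p$,*

(iii) *$H_2(G,\mathbb Z_p)^-=0$.*

**Proof:** Clearly (ii) implies (i). If (i) holds, then $H^2(G,\mathbb Q_p/\mathbb Z_p)^-$ has no element of order $p$ by [14] corollary 1.2. By duality this is (iii).

Assume (iii), and apply theorem 3.4 with an $n$ such that $G_{n-1}=1$. Then $\mathcal G(k)_{n-1}=\mathcal G(k)_n$, so this group is trivial and $\mathcal G(k)\cong G$. $\square$

**Corollary 3.6**

(i) *Assume $(*)$. Every finite Schur $\sigma$-group is the $p$-class tower group of infinitely many CM-fields $k$, and these satisfy $Cl(k^+)=0$.*

(ii) *There are CM-fields $k$ with $3$-class group $Cl(k)=Cl(k)^-\cong(\mathbb Z/3)^2$ whose $3$-class field tower is finite and arbitrarily long.*

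**Proof:** A pro-$p$-group with finite abelianization and as many relations as generators has trivial multiplicator. This gives (i). For (ii) take the groups of [1] and note that $p=3$ satisfies $(*)$. $\square$

**Remark:** The results above hold for every odd $p$ for which the conclusion of lemma 3.1 is true. By work of Horie [6], the primes violating $(*)$, if there are any, have density zero.
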